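# $p$-adic $L$-functions for $\mathrm{GL}(n)\times\mathrm{GL}(m)$ over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ and $\sigma$ be cohomological cuspidal representations of $\mathrm{GL}_n$ and $\mathrm{GL}_m$ over a totally real field, of regular weight and nearly ordinary at $p$, with weights in the same relative position at all real places. For all $(n,m)\ne(1,1)$ we construct a bounded $p$-adic measure interpolating the twisted critical values of $L(s,\pi\times\sigma)$. We assume neither self-duality nor interlacing of the weights. The case $m=1$ gives standard $p$-adic $L$-functions for $\mathrm{GL}_n$ in every rank. We deduce the non-vanishing of almost all cyclotomic twists of central values.

## 1. Introduction

### 1.1. Previous results

Coates and Perrin-Riou [CPR] conjectured that the twisted critical values of an ordinary motive are interpolated by a bounded measure.

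Building on work of Schmidt and Kazhdan–Mazur–Schmidt, Januszewski [J1] constructed such measures for $\mathrm{GL}_n\times\mathrm{GL}_{n-1}$ over totally real fields, one for each critical point. The method needs balanced (interlacing) weights. In [J2] he obtained a single measure, over any number field, with periods depending on the critical point. He also deduced non-vanishing of central values, and noted that the unbalanced case is open. Liu and Sun [LS] determined the exact factors at $p$ and $\infty$.

To my knowledge, apart from $\mathrm{GL}_1$, only two further cases are known for representations that are not functorial lifts:

- $\mathrm{GL}_2\times\mathrm{GL}_2$, by Hida [Hi] and Panchishkin.
- $\mathrm{GL}_3\times\mathrm{GL}_1$ over $\mathbb Q$, by Loeffler and Williams [LW]. Dimitrakopoulou and Rockwood [DiR] extended this to small slope in 2026.

For $n\ge4$, standard $p$-adic $L$-functions were known only for lifts, such as the symplectic representations of [DJR]; see the introduction of [DiR].

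### 1.2. Results

Let $F$ be totally real of degree $d$, with adèle ring $\mathbb A$. Let $p$ be any prime and $F_p=F\otimes\mathbb Q_p$. Fix any field isomorphism $\mathbb C\cong\mathbb C_p$ and identify the two fields. Each real place $v$ then extends to a map $v:F_p\to\mathbb C_p$. Local $\gamma$-factors refer to the character of $\mathbb A/F$ that equals $e^{2\pi\mathrm ix}$ at the real places. In products of representations, $\times$ denotes normalized induction.

**Blocks.** Let $\pi$ be a cuspidal representation of $\mathrm{GL}_n(\mathbb A)$ such that $\pi\otimes|\det|^{(n-1)/2}$ is regular algebraic. By [Cl] there are integers $a_{v,1}>\dots>a_{v,n}$, the *exponents*, with
$$\pi_v=D(a_{v,1},a_{v,n})\times D(a_{v,2},a_{v,n-1})\times\cdots .$$
Here $D(a,a')$ is the discrete series with parameter $\mathrm{Ind}(z^a\bar z^{a'})$. For odd $n$ the last factor is a *middle character*, $x^a$ or $x^a\,\mathrm{sgn}(x)$, where $a$ is the middle exponent.

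The *weight* $w_\pi=a_{v,i}+a_{v,n+1-i}$ is independent of $v$ and $i$, and $\pi^u=\pi\otimes|\det|^{-w_\pi/2}$ is unitary. The *gaps* are the numbers $a_{v,i}-a_{v,i+1}$. All gaps are at least $2$ exactly when the cohomological weight is regular, as assumed in [J1].

We call $\pi$ a *block* if it is also nearly ordinary. This means that $\pi_p$ is a subquotient of $\alpha_1\times\dots\times\alpha_n$, for characters $\alpha_i$ of $F_p^\times$ with
$$\Big|\alpha_i(x)\prod_v v(x)^{a_{v,i}}\Big|_p=1\qquad(x\in F_p^\times).\tag{1}$$

**Characters.** Let $\mathcal G$ be the Galois group of the maximal totally real abelian extension of $F$ unramified outside $p$. Let $\mathfrak X_j$ be the set of Hecke characters $\chi$ unramified outside $p\infty$ with $\chi_v(x)=x^j$ at all real places. Each gives a character $\hat\chi(x)=\chi(x_f)\mathrm{Nm}(x_p)^j$ of $\mathcal G$. Thus $\mathfrak X_0$ is the group of finite order characters of $\mathcal G$. Let $\mathfrak X_{\rm cyc}\subset\mathfrak X_0$ consist of the characters of the cyclotomic $\mathbb Z_p$-extension.

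A *measure* is a bounded $\mathbb C_p$-valued measure. It is determined by its values on any one $\mathfrak X_j$.

**Critical pairs.** Let $\sigma$ be a second block, of rank $m$, with exponents $b_{v,k}$ and characters $\beta_k$. Let $J$ be the set of $j$ such that $s=0$ is critical for $L(s,\pi\times\sigma\chi)$, $\chi\in\mathfrak X_j$. The gamma factors show that $j\in J$ if and only if the following hold at every real $v$.

- If $(i,k)\neq(n+1-i,m+1-k)$, exactly one of $a_{v,i}+b_{v,k}+j$ and $a_{v,n+1-i}+b_{v,m+1-k}+j$ is positive.
- If $nm$ is odd, the product of $x^j$ and the two middle characters is $x^t$ with $t\ge1$, or $x^t\mathrm{sgn}(x)$ with $t\le0$.

So $J$ is an interval, and $P_v=\{(i,k):a_{v,i}+b_{v,k}+j\ge1\}$ is independent of $j\in J$. We call $(\pi,\sigma)$ a *critical pair* if $J\neq\emptyset$ and $P_v=P$ is independent of $v$. The second condition is automatic if $F=\mathbb Q$ or $m=1$.

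For $j\in J$ and $\chi\in\mathfrak X_j$ put
$$\mathcal L_{\pi,\sigma}(\chi)=L^{p\infty}(0,\pi\times\sigma\chi)\prod_{(i,k)\in P}\left(\gamma(0,\alpha_i\beta_k\chi_p)^{-1}\prod_{v\mid\infty}\frac{\Gamma(a_{v,i}+b_{v,k}+j)}{(2\pi\mathrm i)^{a_{v,i}+b_{v,k}+j}}\right).$$
Here $L^{p\infty}$ omits the factors at $p$ and $\infty$. This is the modified value of Coates and Perrin-Riou. It is finite: the poles of the $L$-function are not critical, and by (1) no local component of $\alpha_i\beta_k\chi_p$ is trivial.

**Theorem A.** *Let $(\pi,\sigma)$ be a critical pair of blocks of any ranks $(n,m)\ne(1,1)$.*

1. *If all gaps of $\pi$ and $\sigma$ are at least $2$, there are a measure $\mu$ on $\mathcal G$ and constants $c_j\ne0$ such that*
$$\int_{\mathcal G}\hat\chi\,d\mu=c_j\,\mathcal L_{\pi,\sigma}(\chi)\qquad\text{for all } j\in J,\ \chi\in\mathfrak X_j .$$
2. *If all gaps are at least $4$, one can take $c_j=1$ for all $j$.*

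Replacing $\sigma$ by a finite order twist covers all signs and all tame ramification.

**Corollary B.** *In the situation of Theorem A(1), suppose that $w_\pi+w_\sigma$ is odd and $|J|\ge2$. Then for every finite order Hecke character $\chi_0$,*
$$L(\tfrac12,\pi^u\times\sigma^u\chi_0\chi)\neq0\quad\text{for all but finitely many }\chi\in\mathfrak X_{\rm cyc}.$$
*In particular this holds for $L(\frac12,\pi^u\otimes\chi_0\chi)$ whenever $\pi$ is a block of odd weight with all gaps at least $2$.*

**Scope.** Theorem A holds for every isomorphism $\mathbb C\cong\mathbb C_p$ for which (1) holds, and it needs no choice of period. We neither use nor prove Deligne's conjecture that the numbers $\mathcal L_{\pi,\sigma}(\chi)/\Omega$ are algebraic for some period $\Omega$. When they are, the measure $\mu/\Omega$ of part (2) is the one predicted in [CPR]. Our ordinarity is for the Borel subgroup, as in [J2]. The results of [LW] and [DJR] need it only for a maximal parabolic subgroup.

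### 1.3. Method

We add auxiliary representations to both $\pi$ and $\sigma$ to obtain two Eisenstein series on $\mathrm{GL}_{N+1}\times\mathrm{GL}_N$ with balanced weights. There are two main new steps.

- The modular symbols of these two Eisenstein series have bounded denominators. This gives a measure interpolating a product of $L$-values (Theorem 2).
- If a product of functions remains a measure when one factor is translated arbitrarily, then that factor is a measure (Lemma 1).

Several ideas come from earlier work. Mahnkopf [Ma] and Chen [Ch] use an Eisenstein series on the smaller group to prove algebraicity results. Killing constant terms at auxiliary primes is the smoothing device of Cassou-Noguès, Stevens and Darmon–Dasgupta. The use of the open orbit at $p$ follows [J2], [LS] and Loeffler's work on spherical varieties. Schmidt and Hida varied an auxiliary character to remove poles of the symmetric square $p$-adic $L$-function. The deduction of non-vanishing follows Greenberg, [J2] and [DJR].

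## 2. A separation lemma

A function on $\mathfrak X_0$ *is a measure* if it has the form $x\mapsto\int x\,d\mu$ for a measure $\mu$. For $y\in\mathfrak X_0$ write $b^y(x)=b(xy)$.

**Lemma 1.** *Let $a,b:\mathfrak X_0\to\mathbb C_p$ be functions with $a\not\equiv0$. If $a\,b^y$ is a measure for every $y\in\mathfrak X_0$, then $b$ is a measure.*

*Proof.* Write $\mathcal G=\mathcal G_{\rm tors}\times\Gamma$ with $\Gamma\cong\mathbb Z_p^e$. It suffices to treat $b$ on each coset of the group $\hat\Gamma$ of finite order characters of $\Gamma$. The hypothesis is unchanged by translating $a$ or $b$. So we may assume $a(1)\neq0$ and $\mathcal G=\Gamma$.

Measures on $\Gamma$ are bounded power series, and the norm of a measure is the Gauss norm. This norm is multiplicative, since it is the limit of the multiplicative norms of radius $r<1$.

Let $Y\subset\hat\Gamma$ be a finite subgroup. For $\gamma\in\Gamma/Y^\perp$ put
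$$b_\gamma=|Y|^{-1}\sum_{y\in Y}y(\gamma)^{-1}b^y,\qquad g_\gamma=a\,b_\gamma .$$
Then $b_\gamma^y=y(\gamma)b_\gamma$ for $y\in Y$, each $g_\gamma$ is a measure, and $\sum g_\gamma=ab$. We claim that $\|g_\gamma\|\le\|ab\|$ for all $\gamma$.

We may suppose that some $g_\delta$ is nonzero. Put $h=\prod_{1\ne y\in Y}g_\delta^y$, a nonzero measure. As a function, $hg_\gamma$ is a constant times
$$\Big(\prod_{y\in Y}a^y\Big)b_\delta^{|Y|-1}b_\gamma .$$
Hence $(hg_\gamma)^y=y(\gamma\delta^{-1})hg_\gamma$ for $y\in Y$. So the measure $hg_\gamma$ is supported on the coset $\gamma\delta^{-1}$. These supports are disjoint, and therefore
$$\|h\|\,\|ab\|=\Big\|\sum_\gamma hg_\gamma\Big\|=\max_\gamma\|hg_\gamma\|=\|h\|\max_\gamma\|g_\gamma\|.$$
This proves the claim.

The distribution with Fourier transform $b$ gives the coset $\gamma$ the mass $b_\gamma(1)=g_\gamma(1)/a(1)$. Its absolute value is at most $\|ab\|/|a(1)|_p$, independently of $Y$ and $\gamma$. ∎

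## 3. Configurations

Fix $v$ and $j$. To a block placed on the *left* we attach the intervals $[a_{v,n+1-i},a_{v,i}]$ for $i\le\lceil n/2\rceil$. To a block placed on the *right* we attach the images of its intervals under $x\mapsto\frac12-j-x$. A block of odd rank has one degenerate interval, its *point*.

The first criticality condition of §1.2 says that any left interval and any right interval, not both points, are strictly nested. The two sides play symmetric roles.

Let $J_0$ be $\{0\}$ or $\{0,1\}$. A *configuration* for $J_0$ consists of two non-empty finite families of blocks, the left and right sides, satisfying (C1)–(C3).

**(C1)** Every pair $q$ of a left block and a right block is critical, and its critical set contains $J_0$.

**(C2)** Let $v\mid\infty$ and $j\in J_0$. If one side has two points, replace them by the interval they span. Then the intervals of all the blocks form a strictly increasing chain that starts with a point and alternates between the sides.

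The side owning the largest interval is *large*, and the other is *small*. Their total ranks are $N+1$ and $N$ for some $N\ge1$.

**(C3)** There is a set $S$ of $2^{N+2}$ finite places $\ell\nmid p$ at which the following hold, even after twisting each block by an arbitrary unramified character.

- Distinct blocks on the same side have disjoint cuspidal supports.
- No block $\tau$ on the large side has the cuspidal support of $\tilde\tau_\ell$ contained in that of the small side, as a multiset.

Twisting any block by an element of $\mathfrak X_0$ gives another configuration.

List the exponents of the large side as $a_{v,1}>\dots>a_{v,N+1}$ and those of the small side as $b_{v,1}>\dots>b_{v,N}$. By (C2),
$$a_{v,i}+b_{v,k}+j\ge1\iff i+k\le N+1\qquad(j\in J_0).\tag{2}$$
These orderings are determined by the sets $P$ of the pairs, so they do not depend on $v$. We order the characters $\alpha_i,\beta_k$ accordingly, and (1) still holds.

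Let $\mathcal D$ be the open disc of continuous characters of the cyclotomic $\mathbb Z_p$-quotient of $\mathcal G$.

**Theorem 2.** *For every configuration there is a measure $\nu$ with*
$$\nu(\hat\chi)=\prod_q\mathcal L_q(\chi)\qquad(j\in J_0,\ \chi\in\mathfrak X_j).$$
*On each disc $x\mathcal D$ with $x\in\mathfrak X_0$, it either vanishes identically or has finitely many zeros.*

## 4. Proof of Theorem 2

Put $G=\mathrm{GL}_{N+1}\times\mathrm{GL}_N$ and $H=\mathrm{GL}_N$. We embed $H$ in $\mathrm{GL}_{N+1}$ by $h\mapsto\mathrm{diag}(h,1)$, and diagonally in $G$. Let $\bar B$ be the lower triangular subgroup of $G$ and $U$ the upper unipotent subgroup. Let $Q_i\subset\mathrm{GL}_{N+1}$ be the standard parabolic of type $(i,N+1-i)$.

### 4.1. The Eisenstein series

Order the blocks $\tau_1,\tau_2,\dots$ of the large side by decreasing weight, and put
$$\Pi=(\tau_1\times\tau_2\times\cdots)\otimes|\det|^{-N/2}.$$
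Define $\Sigma$ in the same way from the small side, with the twist $|\det|^{(N-1)/2}$. The following facts hold for both.

**(E1)** The Eisenstein series $E(f)$ is holomorphic at $\Pi$. Its constant term along $Q_i$ is a sum over the sets $I$ of blocks of total rank $i$. The value at $g$ of the $I$-th term is a linear function of $(M_If)(g)$, where $M_I:\Pi\to\Pi_I\times\Pi_{I^c}$ is the standard intertwining operator. The Whittaker coefficient of $E(f)$ is a nonzero constant times the product of the local Whittaker functions.

Indeed, the normalized local operators are holomorphic in the closed positive chamber [MW1, I.10]. The global normalizing factors are products of terms
$$\frac{L(s,\tau^u\times\tilde\tau'^u)}{\varepsilon(s)\,L(1+s,\tau^u\times\tilde\tau'^u)},\qquad s\ge0.$$
The numerators are entire by (C3), and the denominators are nonzero [Sh]. So all cuspidal constant terms are holomorphic, and hence so is $E(f)$. The same applies to $\Pi_I$ and $\Pi_{I^c}$. The formulas for the constant term and the Whittaker coefficient are those of [MW2, II.1.7] and [Sh].

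**(E2)** Every local component of $\Pi$ is a standard module. Hence its Whittaker map is injective, and its unique generic constituent is a submodule ([JS], [Ja, §2]).

At real places this holds because the blocks are essentially tempered. At finite places the exponents of a unitary generic representation lie in $(-\frac12,\frac12)$. So two segments occurring in the wrong order have centres less than $1$ apart. They are unlinked and can be interchanged.

**(E3)** For real $v$, the generic constituent $\Pi_v^0$ is the twist by $|\det|^{-N/2}$ of
$$D(a_{v,1},a_{v,N+1})\times D(a_{v,2},a_{v,N})\times\cdots.$$
This is one of the generic cohomological representations of [JLS].

By (C2) we need only consider a side with two points, given by characters $\chi_1,\chi_2$. Criticality against the third point gives $\chi_1/\chi_2=x^t\mathrm{sgn}(x)$ with $t\ne0$. So $\chi_1\times\chi_2$ has the required discrete series as a constituent.

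### 4.2. Vectors away from $p\infty$

For a local vector $\Phi$ of $\Pi\otimes\Sigma$, with Whittaker function $W_\Phi$ on $G$, put
$$Z(s,\Phi,\chi)=\int_{(U\cap H)\backslash H}W_\Phi(h)\chi(\det h)|\det h|^s\,dh .$$
At a finite place $\ell$, the integrals $Z(s,\Phi,1)$ span $L_\ell(s)\mathbb C[q_\ell^{\pm s}]$, where $L_\ell(s)$ is the product of the local $L$-factors of all the pairs. This follows from (E2) and [JPSS, §9]. For $\ell\nmid p$ choose $\Phi_\ell$ with $Z(s,\Phi_\ell,1)=L_\ell(s)$, spherical for almost all $\ell$.

At places of $S$ we choose more carefully. For each $i$, the sets $Q_iwH$, with $w$ a permutation matrix, are just two double cosets. They are closed, because $Q'=w^{-1}Q_iw\cap H$ is parabolic in $H$.

To each proper non-empty set $I$ of blocks of $\Pi$, of rank $i$, and each of these two double cosets, assign its own place $\ell\in S$. By (C3), $\Pi_\ell$ is irreducible, so we may identify it with $\Pi_{I,\ell}\times\Pi_{I^c,\ell}$. Let $\Pi'_\ell$ be the $H(F_\ell)$-stable subspace of sections that vanish on $Q_iwH$.

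**Lemma 3.** *We can choose $\Phi_\ell$ in $\Pi'_\ell\otimes\Sigma_\ell$.*

*Proof.* The functions $Z(s,\Phi,1)/L_\ell(s)$ with $\Phi\in\Pi'_\ell\otimes\Sigma_\ell$ form an ideal of $\mathbb C[q_\ell^{\pm s}]$. Suppose they have a common zero $s_0$. Evaluation at $s_0$ then gives a nonzero invariant pairing between $\Pi_\ell/\Pi'_\ell$ and $\Sigma_\ell|\det|^{s_0}$.

Restriction to the closed double coset identifies $\Pi_\ell/\Pi'_\ell$ with a representation parabolically induced from $Q'$. One factor of the Levi subgroup of $Q'$ acts on the inducing representation through copies of an unramified twist of $\Pi_{I,\ell}$ or of $\Pi_{I^c,\ell}$.

By duality and Frobenius reciprocity, an unramified twist of the contragredient of that representation occurs in a Jacquet module of $\Sigma_\ell$. This contradicts (C3). So the ideal contains $1$. ∎

Take arbitrary vectors at $p\infty$, and write the resulting automorphic form as a finite sum of products $\phi\otimes\phi'$ of Eisenstein series of pure tensors. By (E1) and Lemma 3, we can do this so that every $\phi$ satisfies
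$$\phi_{Q_i}(g)=0\quad\text{if, for some permutation matrix } w,\ \ g_\ell\in Q_i(F_\ell)wH(F_\ell)\text{ for all }\ell\in S.\tag{3}$$
Indeed, $M_I$ is a tensor product of local operators, and the $I$-th term vanishes at its assigned place.

### 4.3. Vectors at $p$ and $\infty$

Let $z=(z_{N+1},z_N)\in G(\mathbb Z)$ be the element defined in [LLSS, §1.3]. Its components have determinant $1$, and $h\mapsto\bar Bzh$ is an open immersion $H\to\bar B\backslash G$. Put
$$n_0=\#\{(i,k):1\le k<i,\ i+k\le N+1\}.$$

**At $p$.** Let $\theta=(\alpha_i|\cdot|^{-N/2};\,\beta_k|\cdot|^{(N-1)/2})$. Let $f\in\mathrm{Ind}_{\bar B}^G\theta$ be supported on $\bar B(F_p)U(\mathcal O_p)$ and equal to $1$ on $U(\mathcal O_p)$, where $\mathcal O_p=\mathcal O_F\otimes\mathbb Z_p$. It is fixed by the group $K_p=\bar B_0U(\mathcal O_p)$, where $\bar B_0$ is a small principal congruence subgroup of $\bar B(\mathcal O_p)$.

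By (1), $\alpha_i/\alpha_{i'}\ne|\cdot|^{-1}$ for $i<i'$ at every prime above $p$, and likewise for the $\beta_k$. So the contragredient of $\mathrm{Ind}_{\bar B}^G\theta$ is a standard module, and the generic constituent of $\mathrm{Ind}_{\bar B}^G\theta$ is a quotient. By (E2), the Whittaker function of $f$ is therefore that of a $K_p$-fixed vector $\Phi_p\in\Pi_p\otimes\Sigma_p$.

In $G(F_p)$ put
$$t=\big(\mathrm{diag}(p^N,\dots,p,1),\ \mathrm{diag}(p^{N-1},\dots,1)\big),\quad g_r=z^{-1}t^r,\quad L_r=H(F_p)\cap g_rK_pg_r^{-1}.$$
We have $f(zhg_r)=f(t^rg_r^{-1}hg_r)$. This is nonzero exactly when $zhz^{-1}=\bar bu$ with $\bar b\in\bar B(F_p)$ and $u\in t^rU(\mathcal O_p)t^{-r}$.

By the open immersion, the set of such $h$ shrinks to $\{1\}$ as $r\to\infty$. For large $r$ it follows that $\bar b\in\bar B_0$, and then $g_r^{-1}hg_r\in K_p$. So for large $r$ the function $h\mapsto f(zhg_r)$ is $f(t)^r$ times the characteristic function of $L_r$, and $L_r$ shrinks to $\{1\}$.

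The theorem of Li–Liu–Su–Sun [LLSS, Theorem 1.6(b)] gives
$$\int_{H(F_p)}f(zhg_r)\chi(\det h)|\det h|^sdh=\pm\chi_p(-1)^{n_0}\prod_{i+k\le N+1}\gamma(s,\alpha_i\beta_k\chi_p)\cdot Z(s,g_r\Phi_p,\chi),$$
with a sign independent of $\chi$ and $r$. It is proved there for $s$ in a strip, which is non-empty when $\theta$ and $\chi$ are close to unitary. Our integrand has compact support. So the identity continues first to all $s$, and then, keeping $\mathrm{Re}\,s$ large, to all unramified twists of the inducing characters.

For $\chi\in\mathfrak X_j$ we have $\chi_p(-1)=(-1)^{jd}$. Hence, for $r$ large in terms of $\chi$,
$$Z(0,g_r\Phi_p,\chi)=\pm(-1)^{jdn_0}\,\mathrm{vol}(L_r)\,f(t)^r\prod_{i+k\le N+1}\gamma(0,\alpha_i\beta_k\chi_p)^{-1}.\tag{4}$$

**At $\infty$.** Let $V$ be the algebraic representation of $\prod_vG(\mathbb C)$ with highest weight
$$\lambda=(a_{v,i}-N-1+i;\ b_{v,k}+k-1).$$
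We realize it as functions with $\mathbf e(\bar bg)=\lambda(\bar b)\mathbf e(g)$. Both $G(F_\infty)$ and $G(F_p)$ act on $V$, and the two actions agree on $G(F)$.

By (2) and the branching law, for each $j\in J_0$ there is a unique $\mathbf e_j\in V$ with
$$h\,\mathbf e_j=\mathrm{Nm}(\det h)^{-j}\mathbf e_j\quad(h\in H),\qquad \mathbf e_j(z)=1.$$
Let $\mathbf e^+$ be the highest weight vector with $\mathbf e^+(1)=1$. Then $z\mathbf e_j-\mathbf e^+$ is a sum of vectors of lower weight. So, $p$-adically,
$$\lambda(t)^rg_r^{-1}\mathbf e_j\longrightarrow\mathbf e^+\qquad(r\to\infty).\tag{5}$$

The number $u=\lambda(t)f(t)$ is a $p$-adic unit. Indeed, on the diagonal torus the character $\lambda f$ has components
$$\alpha_i(x)\prod_vv(x)^{a_{v,i}}\cdot(|x|\mathrm{Nm}\,x)^{i-N-1},\qquad \beta_k(x)\prod_vv(x)^{b_{v,k}}\cdot(|x|\mathrm{Nm}\,x)^{k-1},$$
and these are units by (1).

Let $K_\infty\subset G(F_\infty)$ be the product of the special orthogonal groups. Put $D=dN(N+1)/2$, and let $\mathbf h$ span the line $\bigwedge^D(\mathfrak h/\mathfrak h\cap\mathfrak k)$.

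We use the non-vanishing theorem and period relation of Jin–Liu–Sun [JLS, Theorem 1.6]. It applies to all generic cohomological representations, tempered or not. It gives a cocycle
$$c\in C^D(\mathfrak g,K_\infty;\Pi^0_\infty\otimes\Sigma^0_\infty\otimes V^\vee),$$
independent of $j$, with the following property. At each real place, the zeta integral of $\langle\mathbf e_j,c(\mathbf h)\rangle$ against $x^j$, divided by the local $L$-factor, is a fixed nonzero constant times $\mathrm i^{-jN(N+1)/2}(-1)^{jn_0}$.

By (E3) and (2), that $L$-factor is $\prod_{i+k\le N+1}\Gamma_{\mathbb C}(a_{v,i}+b_{v,k}+j)$. So there is $C_\infty\ne0$ such that, for all $j\in J_0$ and $\chi\in\mathfrak X_j$,
$$Z\big(0,\langle\mathbf e_j,c(\mathbf h)\rangle,\chi\big)=C_\infty(-1)^{jdn_0}\prod_{v\mid\infty}\ \prod_{i+k\le N+1}\frac{\Gamma(a_{v,i}+b_{v,k}+j)}{(2\pi\mathrm i)^{a_{v,i}+b_{v,k}+j}}.\tag{6}$$

### 4.4. Bounded denominators

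The cocycle $c$ and the finite vectors involve finitely many forms $\phi\otimes\phi'$ as in (3). Choose a neat level $K=K^pK_p$ fixing them all. We obtain a closed $V^\vee$-valued $D$-form $\omega$ on
$$X=G(F)\backslash G(\mathbb A)/K_\infty K.$$

Let $E\subset\mathbb C_p$ be any finite extension of $\mathbb Q_p$ containing every $v(F)$, with ring of integers $\mathcal O$. Let $V_{\mathcal O}$ be a $G(\mathcal O_p)$-stable lattice in the natural $E$-form of $V$, containing $\mathbf e^+$. Let $\mathcal V$ be the local system on $X$ with fibre $g_pV_{\mathcal O}\subset V$ at $g$. Put
$$X_r=H(F)\backslash H(\mathbb A)/(H(\mathbb A)\cap K_\infty K^p)L_r,\qquad \iota_r:X_r\to X,\quad h\mapsto hg_r.$$
Then $X_r$ is an oriented $D$-manifold and $\iota_r$ is proper.

**Lemma 4.** *The functions $h\mapsto(\phi\otimes\phi')(hg_r)$ decrease rapidly on $H(F)\backslash H(\mathbb A)$. There is a finitely generated $\mathcal O$-module $\mathcal N\subset\mathbb C_p$, independent of $r$, such that*
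$$\int_{X_r}\langle\xi,\iota_r^*\omega\rangle\in\mathcal N$$
*for every global section $\xi$ of $\iota_r^*\mathcal V$. For sections of $\iota_r^*\mathcal V\otimes\mathcal O_{\mathbb C_p}$ the integral lies in $\mathcal O_{\mathbb C_p}\mathcal N$.*

*Proof. Step 1: reduction theory.* We use Siegel sets $\Omega A\,\mathrm O_k(F_\infty)$ in $\mathrm{GL}_k(F_\infty)$. Here $\Omega$ is a compact semialgebraic set of upper triangular matrices. The set $A$ consists of the positive real diagonal matrices whose consecutive ratios are at least a given positive constant.

Let $\Delta_i(x)$ be the ratio of the $i$-th and $(i+1)$-st diagonal entries in the Iwasawa decomposition of $x$ at one fixed real place. Let $\|x\|$ be the Euclidean norm of $(x,x^{-1})$. We use three facts from [Bo].

- $X$ is the image of $\mathfrak S\times C$, for a product $\mathfrak S$ of two Siegel sets and a finite set $C\subset G(\mathbb A_f)$.
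- Only finitely many rational elements $\gamma$ move a point of a given set (Siegel set)$\times$(compact set) into that set.
- Such a $\gamma$ changes $\Delta_i$ of that point by a bounded factor. It lies in $Q_i(F)$ if $\Delta_i$ is large enough there.

Thus $X$ is a quotient of $\mathfrak S\times C$ by a proper semialgebraic equivalence relation. By [vdD, Ch. 10] we can realize $X$ as a closed semialgebraic subset of a Euclidean space, so that all maps from Siegel sets are proper and semialgebraic. The same holds for $X_r$. By Łojasiewicz's inequality, the norm on $\mathfrak S$ and the Euclidean norm $|\cdot|$ on $X$ are polynomially bounded in terms of each other.

*Step 2: a region of rapid decay.* Let $\tilde Y$ be the set of $(x,x';g,g')\in\mathfrak S\times C$ such that, for some $i$,
$$\Delta_i(x)\ge\|(x,x')\|^{1/(2N)}\quad\text{and every }\phi_{Q_i}\text{ vanishes on }\mathrm{GL}_{N+1}(F_\infty)g .$$
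Its image $Y\subset X$ is closed and semialgebraic, and does not depend on $r$. By [MW2, I.2.10] there is a constant $B$ such that
$$|(\phi-\phi_{Q_i})(xg)|\ll_M\|x\|^B\Delta_i(x)^{-M}\quad\text{for every }M.$$
The forms $\phi'$ have moderate growth. So the coefficients of $\omega$ decrease rapidly on $\tilde Y$.

*Step 3: each $\iota_r(X_r)$ lies in $Y$ outside a compact set.* Represent points of $X_r$ by $(h_\infty,h_f)$, with $h_\infty$ in a Siegel set and $h_f$ in a finite set. Let $\mathrm{diag}(y_1,\dots,y_N)$ be the $A$-component of $h_\infty$.

Choose the permutation matrix $w$ that keeps the order of $y_1,\dots,y_N$ and inserts the last entry $1$ just after the last $y_k\ge1$. If there is no such $y_k$, insert it in front. Then $wh_\infty$ lies in a fixed Siegel set of $\mathrm{GL}_{N+1}$. In particular $\iota_r$ is semialgebraic.

One diagonal entry equals $1$, so $\Delta_i(wh_\infty)\gg\|h_\infty\|^{1/N}$ for some $i$. Write $g_{r,1}$ for the first component of $g_r$. It is trivial at $S$, so by (3) every $\phi_{Q_i}$ vanishes on $\mathrm{GL}_{N+1}(F_\infty)wh_fg_{r,1}$.

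We now move the point $(w,1)hg_r$ into $(\mathfrak S\times C)K$ by one of finitely many rational elements. This changes $\Delta_i$ and the norm by bounded factors. For large $\|h_\infty\|$ the first component of the rational element lies in $Q_i(F)$, so the vanishing is preserved. Hence the point lies in $Y$ once $\|h_\infty\|$ is large in terms of $r$. This also proves the first assertion of the lemma.

*Step 4: homology.* Put $Y_R=Y\cup\{x\in X:|x|\le R\}$. By Hardt triviality [vdD, Ch. 9], the pair $(X,Y)$ is a product over $|x|\in[R_0,\infty)$ for some $R_0$. So $Y_{R_0}\subset Y_R$ is a proper homotopy equivalence for $R\ge R_0$. The Borel–Moore homology
$$\mathcal H=H_D^{BM}(Y_R,\mathcal V)$$
is therefore independent of $R\ge R_0$. By triangulation it is finitely generated over $\mathcal O$, and it is computed by finite sums of oriented semialgebraic cells carrying flat sections.

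After subdivision each such cell is relatively compact or lifts to $\tilde Y$, where its section is a constant vector. The volumes of its truncations $|x|\le T$ and of its slices $|x|=T$ grow at most polynomially in $T$. By Step 2, $\omega$ is therefore integrable over every such $D$-chain. Applying Stokes' theorem to truncations shows that it has integral zero over every boundary.

So integration defines an $\mathcal O$-linear map $\mathcal H\to\mathbb C=\mathbb C_p$. Let $\mathcal N$ be its image. By Step 3, $(X_r,\xi)$ pushes forward to a cycle in some $Y_R$, so its integral lies in $\mathcal N$. The last assertion follows because $\mathcal O_{\mathbb C_p}$ is flat over $\mathcal O$. ∎

### 4.5. The measure

Let $j\in J_0$ and $\chi\in\mathfrak X_j$. For large $r$, the formula $\xi_\chi(h)=\chi(\det h_f)\mathbf e_j$ defines a section of $V$ over $X_r$. It satisfies
$$(h_pg_r)^{-1}\xi_\chi(h)=\hat\chi(\det h)\,g_r^{-1}\mathbf e_j.\tag{7}$$
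Up to a fixed constant, $\mathrm{vol}(L_r)\int_{X_r}\langle\xi_\chi,\iota_r^*\omega\rangle$ is the value at $s=0$ of
$$\int_{H(F)\backslash H(\mathbb A)}E(\Phi)(hg_r)\,\chi(\det h)|\det h|^s\,dh,\qquad \Phi_\infty=\langle\mathbf e_j,c(\mathbf h)\rangle .$$
This integral is entire in $s$ by Lemma 4.

The mirabolic subgroup is contained in $Q_iH$ for every $i$. So by (3) each $\phi(\,\cdot\,g_{r,1})$ is cuspidal on the mirabolic subgroup. This is all that the proof of the Fourier–Whittaker expansion on that subgroup uses [Co, Lecture 4].

For large $\mathrm{Re}\,s$ the integral therefore unfolds to a nonzero constant times the product of the local zeta integrals. Absolute convergence follows from the usual gauge estimates for $W_\phi$ and the moderate growth of $\phi'$. Now (2), (4) and (6) give, for $r$ large in terms of $\chi$,
$$\lambda(t)^r\int_{X_r}\langle\xi_\chi,\iota_r^*\omega\rangle=C_0\,u^r\prod_q\mathcal L_q(\chi),\tag{8}$$
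where $C_0\ne0$ is independent of $j$, $\chi$ and $r$.

Let $\varphi=\sum c_\chi\hat\chi$ be a finite linear combination of these characters with $|\varphi|_p\le1$ on $\mathcal G$. By (5) and (7), for large $r$ the sum $\lambda(t)^r\sum c_\chi\xi_\chi$ is a section of $\iota_r^*\mathcal V\otimes\mathcal O_{\mathbb C_p}$. Since $u$ is a unit, Lemma 4 and (8) bound $\big|\sum c_\chi\prod_q\mathcal L_q(\chi)\big|_p$ independently of $\varphi$. These characters span a dense subspace of $C(\mathcal G,\mathbb C_p)$, so the measure $\nu$ exists.

Finally, let $x\in\mathfrak X_0$, and choose $E$ to contain its values. Apply the same argument to $x$ times the characteristic function of a compact open set. The section now lies in $\iota_r^*\mathcal V$. So the absolute values of the masses of $x\nu$ lie in $|C_0^{-1}\mathcal N|_p$, a bounded set that accumulates only at $0$.

The image of $x\nu$ on the cyclotomic quotient therefore attains its norm. If it is nonzero, its power series has a coefficient of maximal absolute value. By Weierstrass preparation it has finitely many zeros. This proves Theorem 2. ∎

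## 5. Factoring the measure

Fix $\kappa\in\mathfrak X_1$ with $\hat\kappa\in\mathcal D$, namely the norm character divided by its Teichmüller part. Let $q$ be a critical pair and $j$ a point of its critical set.

- We call $q$ *bounded at $j$* if some measure $\mu_{q,j}$ satisfies $\mu_{q,j}(\hat\chi)=\mathcal L_q(\chi)$ on $\mathfrak X_j$.
- We call $q$ *nonzero at $j$* if $\mathcal L_q$ has finitely many zeros on each coset of $\mathfrak X_{\rm cyc}$ in $\mathfrak X_j$.

The point $j$ is *central* for $q$ if the sum of the two weights is $1-2j$. **If $j$ is not central, then $q$ is nonzero at $j$.** Indeed, the complete $L$-value is nonzero by [Sh] and the functional equation. The gamma factors are finite by criticality. The factors at $p$ are nonzero once $\chi$ is sufficiently ramified at every prime above $p$.

We call $q$ *good* if it is bounded and nonzero at both $0$ and $1$. Then $\mu_{q,0}$ and $\mu_{q,1}$ are not zero divisors, and we put
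$$R_q=\mu_{q,1}/\mu_{q,0}$$
in the total ring of fractions of the ring of measures.

**Proposition 5.** *Consider a configuration for $J_0$.*

(a) *If all pairs other than $q$ are nonzero at $j\in J_0$, then $q$ is bounded at $j$.*

(b) *Suppose $J_0=\{0,1\}$ and all pairs but at most one are nonzero at both $0$ and $1$. Then all pairs are good, and $\prod_qR_q=1$. Moreover, for each block, the product of $R_q$ over the pairs containing it is a constant.*

*Proof.* (a) Let $q=(\tau,\tau')$ and $b(x)=\mathcal L_q(x\kappa^j)$. Let $a_1$, $a_2$, $a_3$ be the analogous products over the other pairs that contain $\tau$, contain $\tau'$, and contain neither.

Apply Theorem 2 with $\tau,\tau'$ replaced by $\tau y,\tau'y'$. It shows that
$$(b^{y'}a_1)^y\cdot(a_2^{y'}a_3)$$
is a measure for all $y,y'\in\mathfrak X_0$. The second factor is not identically zero. By Lemma 1, $b^{y'}a_1$ is a measure for every $y'$. By Lemma 1 again, $b$ is a measure.

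(b) At most one of $0$ and $1$ is central for the exceptional pair. So at one of them all pairs are nonzero, and $\nu$ does not vanish identically on any disc $x\mathcal D$. By Theorem 2 it has finitely many zeros on each disc. The disc $x\mathcal D$ contains $x\hat\kappa^j\mathfrak X_{\rm cyc}$ for both $j$, so all pairs are nonzero at both points. By (a) they are good.

Now $\prod\mu_{q,0}=\nu=\prod\mu_{q,1}$, which gives $\prod R_q=1$.

Let $R=g/h$ be the product over the pairs containing a given block. Twisting that block by $y$ replaces $R$ by $R^y$ and leaves the other factors unchanged. So $R^y=R$, that is, $g^yh=gh^y$ for all $y$. Evaluating at a point $x_0$ with $h(x_0)\ne0$ shows that $g$ is a constant multiple of $h$. ∎

## 6. Proofs of the main results

By symmetry assume $n\ge m$, so $n\ge2$. Place $\pi$ on the left and $\sigma$ on the right.

**Lemma 6.** *If $n=m$, there are infinitely many $\ell$ at which $\sigma_\ell$ is not an unramified twist of $\tilde\pi_\ell$.*

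*Proof.* Otherwise $L(s,\pi\times\tilde\pi)$ and $L(s,\sigma\times\tilde\sigma)$ have the same Euler factors at almost all places. By the functional equations, the quotient of their archimedean $\gamma$-factors is a finite product of rational functions of $l^{-s}$, for distinct rational primes $l$. If such a product has a zero or a pole, it has a non-real one. The archimedean quotient has only real zeros and poles, so it has none.

For $k\ge1$, consider the order at $s=-k$ of the archimedean $\gamma$-factor of $\pi\times\tilde\pi$. It equals
$$\#\{(v,i,i'):0<a_{v,i}-a_{v,i'}\le k\}$$
plus a term depending only on $n$, $d$ and $k$. Hence $\max_v(a_{v,1}-a_{v,n})=\max_v(b_{v,1}-b_{v,n})$.

But the pair is critical. So the largest interval of one block, the same block for all $v$, strictly contains that of the other. This is a contradiction. ∎

### 6.1. Auxiliary blocks

There are blocks of rank one with any prescribed exponent and signs.

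There are also blocks of rank two with any exponents $x_v>x'_v$ such that $x_v+x_v'$ is independent of $v$. To see this, let $F'$ be the compositum of $F$ with an imaginary quadratic field in which $p$ splits. Use the CM type induced from that field. There is a Hecke character of $F'$ with infinity type $z^{x_v}\bar z^{x'_v}$, and its automorphic induction is cuspidal. Since $F'\otimes\mathbb Q_p=F_p\times F_p$, condition (1) says that the $p$-adic avatar of the character takes unit values, which is true.

Let $\rho$ be a block of rank $e\ge2$, with exponents $a_{v,i}$ and gaps at least $2$. Let $I_1\supset I_2\supset\cdots$ be its intervals. We attach the following auxiliary blocks to $\rho$.

- For $i\le\lceil e/2\rceil$ and $k=1,3$: a block $\rho_{i,k}$ on the opposite side, with exponents $-a_{v,i}-k$ and $-a_{v,e+1-i}+k$.
- For $i\le\lceil e/2\rceil$: a block $\rho_{i,2}$ on the same side, with exponents $a_{v,i}+2$ and $a_{v,e+1-i}-2$.
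- If $e$ is even: a character $\eta_\rho$ on the opposite side, with exponent $-\lfloor w_\rho/2\rfloor$.
- If $e$ is odd: characters $\eta^+_\rho,\eta^-_\rho$ on the opposite side, whose products with each middle character of $\rho$ are $x$ and $x^{-1}\mathrm{sgn}(x)$ respectively. We also take a character $\zeta_\rho$ on the same side, with $(\zeta_\rho\eta_\rho^+)_v=x^{-1}\mathrm{sgn}(x)$ at all real $v$.

For $j=0,1$, the interval of $\rho_{i,k}$ is $I_i$ widened by $k$ at each end, and shifted by $\pm\frac12$ if $k$ is odd. So $I_i,\rho_{i,1},\rho_{i,2},\rho_{i,3}$ form an alternating chain. For $i\ge2$, the interval of $\rho_{i,k}$ lies strictly inside $I_{i-1}$ if the gaps exceed $k$.

For even $e$, the point of $\eta_\rho$ lies inside the smallest interval of $\rho$. For odd $e$, the points of $\eta_\rho^\pm$ span the interval of $\rho_{(e+1)/2,1}$.

We choose these blocks for $\rho=\pi$, and for $\rho=\sigma$ if $m\ge2$. We also choose $\eta_\tau$ for each resulting block $\tau$ of rank two. This gives finitely many auxiliary blocks.

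Next choose a sufficiently large finite set $S$ of places not above $p$, at which all these blocks and $\pi,\sigma$ are unramified. If $n=m$, take places given by Lemma 6. Twist each auxiliary block by a finite order character that is trivial at infinity. Choose these characters so that, for every $\ell\in S$, their restrictions to $\mathcal O_\ell^\times$ have pairwise distinct orders greater than $1$. Highly ramified even Dirichlet characters composed with the norm will do.

Condition (C3) now holds for every family used below. At $\ell\in S$, the support of an auxiliary block is inertially disjoint from those of all the other blocks and their contragredients. The only remaining case is that $\pi$ and $\sigma$ both occur. Then $\pi$ will be on the large side, and either $n>m$ or Lemma 6 applies.

### 6.2. Proof of Theorem A(1)

**Step 1: $\pi$ or $\sigma$ against its auxiliary blocks.** Let $\rho\in\{\pi,\sigma\}$ have rank $e\ge2$. Let $\mathcal C(\rho)$ consist of the blocks $\rho_{i,1}$ with $i\ge2$, together with $\eta_\rho$ if $e$ is even. Then $\rho$ against $\mathcal C(\rho)$ is a configuration for $\{0,1\}$. It remains one after any of these changes:

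- adding $\rho_{1,1}$;
- replacing $\rho_{(e+1)/2,1}$ by $\eta_\rho^+$ and $\eta^-_\rho$, if $e$ is odd;
- replacing one $\rho_{i,1}$ by $\rho_{i,3}$, if the gaps are at least $4$.

Every pair except possibly $(\rho,\eta_\rho)$ has even total weight, so it has no central point. Each auxiliary block lies in only one pair. By Proposition 5(b), all these pairs are good and have constant $R$.

**Step 2: two auxiliary blocks.** Let $q$ be a critical pair of auxiliary blocks, not both of rank one, whose critical set contains $0$ and $1$. We claim that $q$ is good and $R_q=1$.

If the ranks are $2$ and $1$, then $q$ is itself a configuration and Proposition 5(b) applies. If both ranks are $2$, let $\tau$ be the block with the inner interval, and add $\eta_\tau$. This gives a configuration with the two pairs $q$ and $(\tau,\eta_\tau)$. The claim follows from the first case and Proposition 5(b).

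**Step 3: completing $(\pi,\sigma)$.** Suppose that $J_0\subset J$. We first fix the inner end of the chain of intervals.

- If exactly one of $n,m$ is odd, the intervals of $\pi$ and $\sigma$ already form a chain starting with a point.
- If both are even, let $\rho$ own the smallest interval, and add $\eta_\rho$.
- If both are odd, let $\rho$ own the smallest non-degenerate interval. Add the one of $\eta_\rho^\pm$ for which the point of $\rho$ lies between the other two points.

Next, whenever two intervals $I_i\subset I_{i-1}$ of the same block $\rho$ are adjacent in the chain, add $\rho_{i,1}$. Finally, if the largest interval belongs to $\sigma$, add $\sigma_{1,1}$.

These choices depend only on $P$, so they are the same for all $v$. The result is a configuration for $J_0$ with $\pi$ on the large side. Every pair other than $(\pi,\sigma)$ either occurs in Step 1, or consists of two auxiliary blocks that are not both of rank one.

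**Step 4: conclusion.** Suppose $\{0,1\}\subset J$. By Steps 1 and 2, all pairs other than $(\pi,\sigma)$ are good with constant $R$. By Proposition 5(b), $(\pi,\sigma)$ is good and
$$R_{\pi,\sigma}=\prod_{q\ne(\pi,\sigma)}R_q^{-1}\tag{9}$$
is a nonzero constant.

If $|J|\ge2$, apply this to $(\pi,\sigma\kappa^j)$ for all consecutive $j,j+1\in J$. We find that $q=(\pi,\sigma)$ is bounded and nonzero at every $j\in J$, and that the measures $\mu_{q,j}$ are proportional. Any one of them serves as $\mu$.

If $|J|=1$, we may assume $J=\{0\}$, and we use Step 3 with $J_0=\{0\}$. The pairs from Step 1 are nonzero at $0$. We check that $0$ is not central for the pairs of two auxiliary blocks.

- If $nm$ is odd, all weights are even.
- If $nm$ is even, $J$ is stable under $j\mapsto1-w_\pi-w_\sigma-j$, so $w_\pi+w_\sigma=1$. These pairs then have total weight $-1$ or $0$.

Proposition 5(a) now gives the measure. ∎

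### 6.3. Proof of Theorem A(2)

By (9) and Step 2, it suffices to show that $R=1$ for all the pairs in Step 1. We write $R(\rho,\tau)$ for $R_{(\rho,\tau)}$ and use the relation $\prod_qR_q=1$ repeatedly. The basic configuration gives
$$\prod_{\tau\in\mathcal C(\rho)}R(\rho,\tau)=1.\tag{10}$$
Adding $\rho_{1,1}$ gives $R(\rho,\rho_{1,1})=1$.

Let $i\ge2$. Replacing $\rho_{i,1}$ by $\rho_{i,3}$ gives $R(\rho,\rho_{i,1})=R(\rho,\rho_{i,3})$. Since the gaps are at least $4$, we may instead add both $\rho_{i,2}$ and $\rho_{i,3}$ to the basic configuration. The pairs containing $\rho_{i,2}$ have $R=1$ by Step 2. Hence $R(\rho,\rho_{i,3})=1$, and so $R(\rho,\rho_{i,1})=1$.

If $e$ is even, (10) now gives $R(\rho,\eta_\rho)=1$, and we are done.

If $e$ is odd, the second change in Step 1 gives
$$R(\rho,\eta_\rho^+)R(\rho,\eta_\rho^-)=1.$$
Form one more configuration. On one side put $\rho$ and $\zeta_\rho$. On the other put $\eta_\rho^+$ and $\mathcal C(\rho)$, with $\rho_{(e+1)/2,3}$ in place of $\rho_{(e+1)/2,1}$. Condition (C2) holds: with $\rho$ on the left and $a=w_\rho/2$, the chain begins
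$$\{a-\tfrac12-j\}\subset[a-2,a]\subset[a-\tfrac52-j,\ a+\tfrac72-j].$$
All weights are even, so Proposition 5(b) applies. With the values already found it gives
$$R(\rho,\eta_\rho^+)\,R(\zeta_\rho,\eta_\rho^+)=1.$$

For the pair $(\zeta_\rho,\eta^+_\rho)$ the set $P$ is empty. Its modified values $L^{p\infty}(0,\zeta_\rho\eta_\rho^+\chi)$, for $j=0,1$, are values of finite order Hecke $L$-functions at $-1$ and $0$. By Deligne and Ribet [DeR], a single quotient of measures interpolates both sets of values. So $R(\zeta_\rho,\eta_\rho^+)=1$, and therefore $R(\rho,\eta_\rho^\pm)=1$. ∎

### 6.4. Proof of Corollary B

Since $w_\pi+w_\sigma$ is odd, $nm$ is even. So $J$ is unchanged by finite order twists of $\sigma$. It is a symmetric interval, so it contains the central point $j=(1-w_\pi-w_\sigma)/2$.

Replace $\sigma$ by its twist by the finite order character $\chi_0|\cdot|^j\kappa^{-j}$. By Step 4 the new pair is nonzero at $j$. On the coset $\kappa^j\mathfrak X_{\rm cyc}$ this gives the assertion.

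For the last statement take $\sigma=1$. If $w_\pi$ is odd, then $n$ is even, and $|J|=\min_v(a_{v,n/2}-a_{v,n/2+1})\ge2$. ∎
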